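\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calG}{\mathcal G}
\newcommand{\calE}{\mathcal E}
\newcommand{\calO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Sharp growth for the cubic Szeg\H{o} equation]
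{Hankel operators and the sharp growth rate of turbulent solutions
of the cubic Szeg\H{o} equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cubic Szeg\H{o} equation, Hankel operators, growth of Sobolev norms}

\begin{abstract}
We find the maximal growth rate of Sobolev norms for the cubic Szeg\H{o}
equation on the real line. For every $s>1/2$ and every solution in $W^{s,2}$,
the $W^{s,2}$ norm is at most $\exp(o(t^{1/2}))$ and the supremum norm is
$o(t^{1/4})$. Both bounds are optimal: any prescribed rate of this form is
exceeded by generic solutions along a sequence of times. We also show that
the Sobolev norms tend to infinity for generic data, and for all data whose
Hankel operator has a multiple singular value.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The cubic Szeg\H{o} equation and turbulent solutions}

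Let $H^2\subset L^2(\bbR)$ be the Hardy space of the upper half-plane
$\bbC_+$, with norm $\norm{\cdot}$ and inner product $\jap{\cdot,\cdot}$
(linear in the first argument), and let $\bbP_+:L^2(\bbR)\to H^2$ be the
orthogonal projection. We write $W^s=W^{s,2}(\bbC_+)$ for the space of
$f\in H^2$ with
$$
\norm{f}_s^2=\frac1{2\pi}\int_\bbR(1+\abs{\xi})^{2s}\abs{\widehat f(\xi)}^2d\xi<\infty,
$$
and $W^\infty$ for the Fr\'echet space $\bigcap_sW^s$. Pocovnicu \cite{Po1,Po2}
proved that the \emph{cubic Szeg\H{o} equation}
\begin{equation}
i\partial_tu=\bbP_+(\abs{u}^2u),\qquad u=u(x,t),\quad u(\cdot,0)=u_0,
\label{sz}
\end{equation}
is globally well-posed in $W^s$ for $s\geq1/2$. The norms $\norm{u}$ and
$\norm{u}_{1/2}$ are conserved, but higher norms may be unbounded, in which
case the solution is called \emph{turbulent}. G\'erard and Pushnitski
\cite[Theorem 1.1]{GP1} showed that
\begin{equation}
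\int_1^\infty t^{-2}\norm{\partial_xu(t)}\,dt=\infty
\label{gp}
\end{equation}
for a dense $G_\delta$ set of data in $W^1$. This gives almost linear growth
along a sequence of times. Our main result identifies the optimal rate.

\begin{theorem}\label{main}
\begin{enumerate}[\rm (i)]
\item
Let $1/2<s<\infty$. Every solution of \eqref{sz} with $u_0\in W^s$ satisfies
$$
\log(2+\norm{u(t)}_s)=o(\abs{t}^{1/2}),\qquad
\norm{u(t)}_{L^\infty}=o(\abs{t}^{1/4}),\qquad \abs{t}\to\infty.
$$
\item
Let $1/2<s\leq\infty$, and let $\omega:[1,\infty)\to[1,\infty)$ be any
non-decreasing function with $\omega(t)=o(t^{1/2})$. For all $u_0$ in a dense
$G_\delta$ subset of $W^s$ and all finite $r\in(1/2,s]$, we have
\begin{gather}
\limsup_{t\to+\infty}\frac{\log\norm{u(t)}_r}{\omega(t)}=\infty,\qquad
\limsup_{t\to+\infty}\frac{\norm{u(t)}_{L^\infty}^2}{\omega(t)}=\infty,
\label{m1}\\
\int_1^\infty e^{-\omega(t)}\norm{u(t)}_r\,dt=\infty,
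\label{m2}\\
\lim_{t\to+\infty}\norm{u(t)}_r=\infty.
\label{m3}
\end{gather}
\end{enumerate}
\end{theorem}

The case $r=s=1$, $\omega(t)=1+2\log t$ of \eqref{m2} is \eqref{gp}.

Let us compare this with earlier work on the line. The first turbulent
solution, with $\norm{u(t)}_s\gtrsim t^{2s-1}$, was found in \cite{Po2}.
Rational solutions grow at most linearly in $W^1$
\cite[Proposition 9.1]{GP1}. An explicit formula for the flow was obtained in
\cite{GP2}. G\'erard and Grellier \cite{GG3} recently used it to resolve
solutions with simple Lax spectrum into solitons and breathers, in the norm of
$W^{1/2}$. To our knowledge, no solution with superpolynomial growth or with
unbounded supremum norm was known, and no general subexponential upper bound
was known.

\subsection{Growth and singular values of Hankel operators}

For $u\in W^s$, $s>1/2$, the anti-linear Hankel operator
$H_uf=\bbP_+(u\overline f)$ is Hilbert--Schmidt on $H^2$, and $H_u^2$ is linear
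and non-negative. Let $\lambda_1^2\geq\lambda_2^2\geq\cdots$ be the positive
eigenvalues of $H_u^2$, repeated according to multiplicity. The numbers
$\lambda_j>0$ are the \emph{singular values} of $H_u$, and they are conserved
by the flow. We set
$$
E(\eta)=\sum_j\log(1+\lambda_j^2/\eta),\qquad
\calG(T)=\inf_{\eta>0}\bigl(T\eta+E(\eta)\bigr).
$$
Theorem~\ref{main}(i) is a consequence of the following estimate.

\begin{theorem}\label{upper}
Let $1/2<s<\infty$ and $u_0\in W^s$. There is $C=C(s,u_0)$ such that
$$
\norm{u(t)}_s\leq Ce^{C\calG(\abs{t})},\qquad \abs{t}\geq1.
$$
In particular, if $\sum_j\lambda_j^q<\infty$ for some $0<q\leq2$, then
$\log(2+\norm{u(t)}_s)=o(\abs{t}^{q/(q+2)})$.
\end{theorem}

In the remark following \cite[Proposition 9.3]{GP1}, it is conjectured that a
multiple singular value always makes the high Sobolev norms unbounded. That
proposition treats rational data with exactly one multiple singular value. Our
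proof of \eqref{m3} also gives the conjecture, in a stronger form.

\begin{theorem}\label{multiple}
Let $1/2<s<\infty$ and $u_0\in W^s$. If $H_{u_0}$ has a multiple singular
value, then $\norm{u(t)}_s\to\infty$ as $\abs{t}\to\infty$.
\end{theorem}

\subsection{Comparison with the unit circle}

Equation \eqref{sz} was introduced on the circle by G\'erard and Grellier
\cite{GG1}. There, for $s>1$, the Hankel operator is trace class. As a result,
solutions are bounded in $L^\infty$ and their Sobolev norms grow at most
exponentially. Thirouin \cite[Appendix A]{Th} gave an elementary proof of the
weaker bound $\exp(Ct^2)$. By \eqref{m1}, the $L^\infty$ bound fails on the line
even in $W^\infty$. Generic superpolynomial growth on the circle was proved in
\cite{GG2} by letting singular values collapse. We borrow from that work the
idea of using many nearby singular values. To reach the sharp rate, we need
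estimates that are uniform in their number.

\subsection{The structure of the paper}

Section~\ref{sec.pre} collects preliminary facts, including a version of the
explicit formula of \cite{GP2}. In Section~\ref{sec.lp} we estimate
$e^{-i\sigma H_u^2}u$ in $L^p$ by conserved quantities alone. In
Section~\ref{sec.up} we prove Theorem~\ref{upper}. We write $u(T)$ in terms of a
linear integral equation whose coefficients come from $u_0$ and whose inverse
operator comes from $u(T)$. The coefficients are regular, and the inverse is
controlled by the $L^p$ estimate.

In Section~\ref{sec.block} we construct small rational data with $N$ poles
whose amplitude reaches order $N^{1/2}$ in a time of order $N^2$.
Section~\ref{sec.vel} contains the proof of Theorem~\ref{multiple}. In
Section~\ref{sec.gen} we prove Theorem~\ref{main}(ii) by adding distant small
perturbations to arbitrary data. The use of Baire's theorem there follows
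\cite{Ha,GG2,GP1}, and Chen \cite{Ch} combined it with distant translations for
the half-wave equation.

\section{Preliminaries}\label{sec.pre}

Until Section~\ref{sec.gen}, we fix $1/2<s<\infty$ and $\gamma\in(0,1)$ with
$s-\gamma>1/2$. Equation \eqref{sz} is invariant under translations, under
$u\mapsto au(x,a^2t)$ for $a>0$, and under
$u\mapsto\overline{u(-x,-t)}$. The last symmetry preserves norms and singular
values, so we only consider positive times.

\subsection{Sobolev estimates}

We also use the norm $\norm{\cdot}_s$ for functions with values in a Hilbert
space. By the Cauchy--Schwarz inequality,
\begin{equation}
\int\abs{\widehat f}\,d\xi\leq C\norm{f}_{s-\gamma},\qquad
\int(1+\abs{\xi})^\gamma\abs{\widehat f}\,d\xi\leq C\norm{f}_s.
\label{wiener}
\end{equation}
In particular, for $f\in W^s$,
\begin{equation}
\abs{f(z)-f(z')}\leq C\norm{f}_s\abs{z-z'}^\gamma,\qquad z,z'\in\overline{\bbC_+}.
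\label{holder}
\end{equation}
Let $u$ be a solution. Splitting $\int\abs{\widehat u}$ at the frequency
$(2+\norm{u}_s)^{1/(s-1/2)}$ gives the Brezis--Gallou\"et inequality \cite{BG}
\begin{equation}
\norm{u(t)}_{L^\infty}^2\leq C\log(2+\norm{u(t)}_s).
\label{bg}
\end{equation}
Since $\norm{\abs{u}^2u}_s\leq C\norm{u}_{L^\infty}^2\norm{u}_s$, Gronwall's
lemma then gives
\begin{equation}
\log(2+\norm{u(t)}_s)\leq e^{C\abs{t-t'}}\log(2+\norm{u(t')}_s),\qquad t,t'\in\bbR.
\label{dexp}
\end{equation}
In \eqref{bg} and \eqref{dexp}, $C$ depends only on $s$ and on an upper bound
for $\norm{u_0}_{1/2}$.

\begin{lemma}\label{poly}
Let $u_0\in W^s$ and $w_\sigma=e^{-i\sigma H_{u_0}^2}u_0$. Then
$\sigma\mapsto w_\sigma$ is smooth with values in $W^s$, and
$\norm{w_\sigma}_s\leq C(1+\abs{\sigma})^{s/\gamma}$.
\end{lemma}
\begin{proof}
For $\xi>0$ we have
$\widehat{H_{u_0}f}(\xi)=\frac1{2\pi}\int_0^\infty
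\widehat{u_0}(\xi+\xi')\overline{\widehat f(\xi')}\,d\xi'$.
By Minkowski's inequality and \eqref{wiener},
$\norm{H_{u_0}f}_s\leq C\norm{u_0}_s\norm{f}_{s-\gamma}$. Hence $H_{u_0}^2$ is
bounded on $W^s$, and
$$
\norm{\partial_\sigma w_\sigma}_s\leq C\norm{w_\sigma}_{s-\gamma}
\leq C\norm{u_0}^{\gamma/s}\norm{w_\sigma}_s^{1-\gamma/s}.
$$
It remains to integrate this inequality.
\end{proof}

\subsection{The Lax pair and resolvent identities}

Let $T_bf=\bbP_+(bf)$ be the Toeplitz operator with symbol $b$. We use the
identity $H_u^2=T_{\abs{u}^2}-T_uT_{\overline u}$ and the Lax equation
$$
\tfrac{d}{dt}H_u=[-iT_{\abs{u}^2}+\tfrac i2H_u^2,H_u],
$$
which holds for solutions in $W^s$; see \cite{Po1} or \cite[Section 2]{GP2}.
They imply $\frac d{dt}H_u^2=-i[T_uT_{\overline u},H_u^2]$. Define unitary
operators $V(t)$ on $H^2$ by
$$
V'(t)=-iT_{u(t)}T_{\overline{u(t)}}V(t),\qquad V(0)=I.
$$
This linear equation can also be solved in the bounded operators on $W^s$, so
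$V(t)$ is bounded on $W^s$. We have $H_{u(t)}^2V(t)=V(t)H_{u_0}^2$, and
\eqref{sz} gives $(V^*u)'=-iH_{u_0}^2V^*u$. Therefore
\begin{equation}
u(t)=V(t)w_t,\qquad V(t)w_\sigma=e^{-i(\sigma-t)H_{u(t)}^2}u(t).
\label{vw}
\end{equation}

For $z\in\bbC_+$, let $R(z)$ be the Toeplitz operator with symbol $(x-z)^{-1}$.
Then
\begin{equation}
R(z)f=\frac{f-f(z)}{x-z},\qquad
\bbP_+(f\overline g)(z)=\frac1{2\pi i}\jap{R(z)f,g}
\label{cauchy}
\end{equation}
for $f\in H^2$ and $g\in H^2\cap L^\infty$. We put
$$
R_t(z)=V(t)^*R(z)V(t),\qquad
L(t)=\frac1{2\pi}\int_0^t\jap{\cdot,w_\sigma}w_\sigma\,d\sigma.
$$
The next lemma is a reformulation of the explicit formula of \cite{GP2}; see
also \cite[Section 2]{GG3}. We include a direct proof.

\begin{lemma}\label{res}
Let $z\in\bbC_+$, and write $R=R(z)$, $R_t=R_t(z)$, $L=L(t)$. Then
\begin{gather}
R=R_t+R_tLR=R_t+RLR_t,
\label{res1}\\
\bigl(V(t)(f+LRf)\bigr)(z)=f(z),\qquad f\in H^2.
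\label{res2}
\end{gather}
\end{lemma}
\begin{proof}
The operators $R$ and $T_{\overline u}$ commute, since both have anti-analytic
symbols. By \eqref{cauchy}, $[R,T_u]f=f(z)Ru$, and so
$[R,T_uT_{\overline u}]f=\frac1{2\pi i}\jap{Rf,u}Ru$. With \eqref{vw}, this gives
$\partial_tR_t=-R_tL'R_t$. Hence $D_1=R_t+R_tLR-R$ and $D_2=R_t+RLR_t-R$ satisfy
$$
D_1'=-R_tL'D_1,\qquad D_2'=-D_2L'R_t.
$$
Both vanish at $t=0$, which proves \eqref{res1}.

Next, $\partial_t(V(t)f)(z)=-\frac1{2\pi}u(z,t)\jap{R_tf,w_t}$ by
\eqref{cauchy}. Thus the time derivative of the left side of \eqref{res2} is
$-\frac1{2\pi}u(z,t)\jap{D_1f,w_t}=0$.
\end{proof}

\section{$L^p$ estimates in terms of the singular values}\label{sec.lp}

In this section $u\in W^s$ is a fixed non-zero function.

\subsection{The resolvent on the negative half-line}

The following lemma rests on a unimodularity identity of the kind familiar from
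the Adamyan--Arov--Krein theory \cite{AAK}.

\begin{lemma}\label{aak}
For $\kappa>0$, we have
$\norm{(I+\kappa H_u^2)^{-1}u}_{L^\infty}\leq\kappa^{-1/2}$.
\end{lemma}
\begin{proof}
Let $b=(I+\kappa H_u^2)^{-1}u$ and $h=H_ub$, so that
$b=\bbP_+(u(1-\kappa\overline h))$. For $g\in H^2\cap L^\infty$,
$$
\int\abs{b}^2\overline g=\jap{u(1-\kappa\overline h),bg}
=\jap{u\overline b,(1-\kappa h)g}
=\jap{h,(1-\kappa h)g}=\int(h-\kappa\abs{h}^2)\overline g.
$$
Also $\int\overline h\,\overline g=0$. Taking $\overline g=(x-z)^{-1}$ with
$z\in\bbC_+$ and passing to imaginary parts, we find that the real function
$\abs{b}^2+\kappa\abs{h}^2-h-\overline h\in L^1+L^2$ has zero Poisson integral.
It therefore vanishes, which means that
$\kappa\abs{b}^2+\abs{1-\kappa h}^2=1$ a.e.\ on $\bbR$.
\end{proof}

\subsection{The resolvent near the spectrum}

We now interpolate between Lemma~\ref{aak} and the $L^2$ resolvent bound, after
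removing the large poles by a Blaschke product.

\begin{lemma}\label{reslp}
Let $2\leq p<\infty$ and $\eta>0$. If $\mu\in\bbC$ and
$\dist(\mu,[0,\lambda_1^2])\geq\eta$, then
$$
\norm{(\mu-H_u^2)^{-1}u}_{L^p}\leq
C_p\,\eta^{-1/2-1/p}\norm{u}^{2/p}e^{9p^2E(\eta)}.
$$
\end{lemma}
\begin{proof}
\emph{Step 1: removing the poles.}
Let $d=\sqrt\eta/p$ and $\Omega=\{\zeta:\Re\zeta>0,\ \abs{\zeta}>d\}$. Set
$$
B(\zeta)=\prod_{\lambda_j>d/2}\frac{\zeta-\lambda_j}{\zeta+\lambda_j},\qquad
F(\zeta)=B(\zeta)\,\zeta\,(\zeta^2-H_u^2)^{-1}u.
$$
The product is finite, and $F$ extends to a holomorphic $H^2$-valued function
near $\overline\Omega$. Let $\zeta\in\overline\Omega$, and let $\lambda$ be zero
or a singular value. Then $\abs{\zeta+\lambda}\geq\abs{\zeta}\geq d$.
Considering $\lambda\leq d/2$ and $\lambda>d/2$ separately, we get
$$
\Bigl|\frac{B(\zeta)\zeta}{\zeta^2-\lambda^2}\Bigr|
\leq\Bigl|\frac{B(\zeta)}{\zeta-\lambda}\Bigr|\leq\frac2d.
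$$
By the spectral theorem,
\begin{equation}
\norm{F(\zeta)}\leq2\norm{u}/d,\qquad\zeta\in\overline\Omega.
\label{F2}
\end{equation}
Write $F(\zeta,z)$ for the value of $F(\zeta)$ at $z\in\bbC_+$. For fixed $z$,
this is a bounded function of $\zeta\in\overline\Omega$. If $\zeta$ is purely
imaginary, then $\abs{F(\zeta,z)}\leq1$ by Lemma~\ref{aak} with
$\kappa=\abs{\zeta}^{-2}$.

\emph{Step 2: interpolation.}
By Fatou's lemma we may assume $\mu\notin(-\infty,0)$. Write $\mu=\zeta^2$ with
$\Re\zeta>0$; then $\abs{\zeta}\geq\sqrt\eta$. Let $\nu$ be the harmonic measure
of $\Omega$ at $\zeta$, restricted to the semicircle in $\partial\Omega$. Its
total mass is
$$
\vartheta=\frac4\pi\Re\arctan\frac d\zeta
\leq\frac4\pi\arctan\frac d{\abs{\zeta}}\leq\frac2p.
$$
By subharmonicity and Step 1,
$\log\abs{F(\zeta,z)}\leq\int\log\abs{F(\zeta',z)}\,d\nu(\zeta')$. Jensen's
inequality then gives
$$
\abs{F(\zeta,z)}^{2/\vartheta}\leq
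\frac1\vartheta\int\abs{F(\zeta',z)}^2d\nu(\zeta').
$$
Since $2\leq p\leq2/\vartheta$, we have $a^p\leq a^2+a^{2/\vartheta}$ for
$a\geq0$. Integrate over a line $\Im z=y$, use \eqref{F2} and let $y\to0$. This
yields
\begin{equation}
\norm{F(\zeta)}_{L^p}^p\leq8\norm{u}^2/d^2=8p^2\norm{u}^2/\eta.
\label{Fp}
\end{equation}

\emph{Step 3: a lower bound for $B$.}
If $\lambda_j>d/2$, then $1<4p^2\lambda_j^2/\eta$. Since
$\abs{\zeta+\lambda_j}^2\leq2\abs{\mu-\lambda_j^2}+4\lambda_j^2$, we obtain
$$
\Bigl|\frac{\zeta+\lambda_j}{\zeta-\lambda_j}\Bigr|
=\frac{\abs{\zeta+\lambda_j}^2}{\abs{\mu-\lambda_j^2}}
\leq2+\frac{4\lambda_j^2}\eta\leq\frac{9p^2\lambda_j^2}\eta
\leq\Bigl(1+\frac{\lambda_j^2}\eta\Bigr)^{9p^2}.
$$
Thus $\abs{\zeta B(\zeta)}\geq\sqrt\eta\,e^{-9p^2E(\eta)}$, and the lemma follows
from \eqref{Fp}.
\end{proof}

\begin{proposition}\label{group}
For $2\leq p<\infty$, $\eta>0$ and $\sigma\in\bbR$,
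$$
\norm{e^{-i\sigma H_u^2}u}_{L^p}\leq
C_p(\lambda_1^2+\eta)\,\eta^{-1/2-1/p}\norm{u}^{2/p}
e^{\abs{\sigma}\eta+9p^2E(\eta)}.
$$
\end{proposition}
\begin{proof}
We have
$e^{-i\sigma H_u^2}u=\frac1{2\pi i}\oint e^{-i\sigma\mu}(\mu-H_u^2)^{-1}u\,d\mu$,
where the contour is $\dist(\mu,[0,\lambda_1^2])=\eta$. Its length is
$2\lambda_1^2+2\pi\eta$, and $\abs{e^{-i\sigma\mu}}\leq e^{\abs{\sigma}\eta}$ on
it. Now apply Lemma~\ref{reslp}.
\end{proof}

\section{The upper bound: proof of Theorem~\ref{upper}}\label{sec.up}

Let $u_0\neq0$ and $T\geq1$. We call a quantity \emph{admissible} if it is
bounded by $Ce^{C\calG(T)}$ with $C$ independent of $T$. Sums, products and
fixed positive powers of admissible quantities are admissible. We must show that
$\norm{u(T)}_s$ is admissible.

The function $T\eta+E(\eta)$ is continuous and tends to infinity at both ends of
$(0,\infty)$. Let $\eta$ be a point where it attains its minimum $\calG(T)$. Then
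$$
e^{\calG(T)}\geq(1+T\eta)(1+\lambda_1^2/\eta),
$$
so $T$, $\eta$ and $1/\eta$ are admissible.

\subsection{An integral equation}

For $t\in\{0,T\}$ and $\sigma,\rho\in[0,T]$, set
$$
U_t(z;\sigma)=(V(t)w_\sigma)(z),\qquad
M_t(z;\sigma,\rho)=\bbP_+\bigl(V(t)w_\sigma\,\overline{V(t)w_\rho}\bigr)(z).
$$
As functions of $z$, these belong to $W^s$ and depend continuously on
$\sigma,\rho$. We regard $U_t(z)$ as a vector in $\calE=L^2(0,T)$, and $M_t(z)$
as a Hilbert--Schmidt integral operator on $\calE$.

\begin{lemma}
For $z\in\overline{\bbC_+}$ and $\sigma\in[0,T]$,
\begin{equation}
U_T(z;\sigma)+i\int_0^TM_0(z;\sigma,\rho)U_T(z;\rho)\,d\rho=U_0(z;\sigma).
\label{inteq}
\end{equation}
For $z\in\bbC_+$, the operator $I+iM_0(z)$ is invertible, and
\begin{equation}
(I+iM_0(z))^{-1}=I-iM_T(z).
\label{inverse}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{cauchy},
$M_t(z;\sigma,\rho)=\frac1{2\pi i}\jap{R_t(z)w_\sigma,w_\rho}$ for
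$z\in\bbC_+$. Thus \eqref{inteq} is \eqref{res2} with $f=w_\sigma$, and it
extends to real $z$ by continuity. Taking matrix elements of \eqref{res1}
between the vectors $w_\sigma$ gives
$M_0=M_T+iM_0M_T=M_T+iM_TM_0$, which is \eqref{inverse}.
\end{proof}

By Lemma~\ref{poly} and the algebra property of Sobolev spaces, the norms
$\norm{U_0}_s$ and $\norm{M_0}_s$ are admissible. Here $U_0$ takes values in
$\calE$ and $M_0$ in the Hilbert--Schmidt class.

\subsection{Invertibility on the real line}

\begin{lemma}\label{invreal}
The operator $I+iM_0(x)$ is invertible for all $x\in\bbR$, and
$\sup_{x\in\bbR}\norm{(I+iM_0(x))^{-1}}$ is admissible.
\end{lemma}
\begin{proof}
Let $p=4/\gamma$. The function $u(T)$ has the same $L^2$ norm and the same
singular values as $u_0$. By \eqref{vw} and Proposition~\ref{group} applied to
$u(T)$, the quantity
$$
Q=\sup_{0\leq\sigma\leq T}\norm{V(T)w_\sigma}_{L^p}
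$$
is admissible. H\"older's inequality in the Cauchy integral gives
$$
\abs{M_T(x+iy;\sigma,\rho)}\leq CQ^2y^{-2/p}=CQ^2y^{-\gamma/2}.
$$
By \eqref{inverse} and \eqref{holder}, there are admissible $K_1,K_2\geq1$ such
that, for $x\in\bbR$ and $0<y\leq1$,
$$
\norm{(I+iM_0(x+iy))^{-1}}\leq K_1y^{-\gamma/2},\qquad
\norm{M_0(x+iy)-M_0(x)}\leq K_2y^\gamma.
$$
Choose $y$ with $y^{\gamma/2}=(2K_1K_2)^{-1}$. A Neumann series shows that
$I+iM_0(x)$ is invertible, with inverse of norm at most $4K_1^2K_2$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{upper}}

Let $\Lambda^s$ be the Fourier multiplier $(1+\abs{\xi})^s$. We have
$$
\bigl|(1+\abs{\xi})^s-(1+\abs{\xi'})^s\bigr|\leq
C(1+\abs{\xi-\xi'})^s+C(1+\abs{\xi-\xi'})^\gamma(1+\abs{\xi'})^{s-\gamma}.
$$
Indeed, the first term suffices if $2\abs{\xi-\xi'}\geq1+\abs{\xi'}$, and
otherwise the second one suffices by the mean value theorem. Young's inequality
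and \eqref{wiener} give
$$
\norm{[\Lambda^s,M_0]U_T}_0\leq C\norm{M_0}_s\norm{U_T}_{s-\gamma}.
$$
By \eqref{inteq}, on the real line we have
$$
(I+iM_0)\Lambda^sU_T=\Lambda^sU_0-i[\Lambda^s,M_0]U_T.
$$
Lemma~\ref{invreal} now yields, with an admissible $K$,
$$
\norm{U_T}_s\leq K(1+\norm{U_T}_{s-\gamma})
\leq K\bigl(1+\norm{U_T}_0^{\gamma/s}\norm{U_T}_s^{1-\gamma/s}\bigr).
$$
We know that $\norm{U_T}_s$ is finite and that
$\norm{U_T}_0=T^{1/2}\norm{u_0}$. Hence
$$
\norm{U_T}_s\leq2K+(2K)^{s/\gamma}T^{1/2}\norm{u_0},
$$
which is admissible. Finally, $u(T)=U_T(\cdot\,;T)$, so \eqref{inteq} with
$\sigma=T$ gives
$$
\norm{u(T)}_s\leq\norm{w_T}_s
+CT^{1/2}\norm{U_T}_s\sup_{0\leq\sigma\leq T}\norm{w_\sigma}_s^2.
$$
Thus $\norm{u(T)}_s$ is admissible.

Suppose now that $\sum_j\lambda_j^q<\infty$ with $0<q\leq2$. Since
$\eta^{q/2}\log(1+\lambda_j^2/\eta)\leq C_q\lambda_j^q$, dominated convergence
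gives $E(\eta)=o(\eta^{-q/2})$ as $\eta\to0$. Taking $\eta=\eps T^{-2/(q+2)}$ in
the definition of $\calG$, we get $\calG(T)\leq(\eps+o(1))T^{q/(q+2)}$ for every
$\eps>0$. This completes the proof. \qed

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Since $H_{u_0}$ is Hilbert--Schmidt, Theorem~\ref{upper} applies with $q=2$. The
$L^\infty$ bound then follows from \eqref{bg}.
\end{proof}

\section{Rational solutions of large amplitude}\label{sec.block}

\subsection{The set-up}

We use the following consequence of the inverse spectral theory of
\cite[Theorems 5.5, 6.2 and 8.1]{GP1}. Only simple singular values occur, and
this case goes back to \cite{Po2}. Below, $\1=(1,\dots,1)^\top\in\bbC^N$.

\begin{theorem}[\cite{Po2,GP1}]\label{quoted}
Let $\lambda_1,\dots,\lambda_N>0$ be distinct, in any order. Let $\kappa_j>0$ and
$\varphi_j(0)\in\bbR$, and put $\varphi_j(t)=\varphi_j(0)+\lambda_j^2t$. Define
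$X_j(t)=\lambda_je^{-i\varphi_j(t)}$ and
$$
Z_{jj}(t)=\lambda_j^2t-\frac i2,\qquad
Z_{jk}(t)=-i\,\frac{\lambda_j^2-\lambda_j\lambda_ke^{-i(\varphi_j(t)-\varphi_k(t))}}
{\lambda_j^2-\lambda_k^2},\quad j\neq k.
$$
Then
\begin{equation}
v(z,t)=-i\bigl\langle\bigl(Z(t)-z\diag(\kappa_j^{-1})\bigr)^{-1}X(t),\1\bigr\rangle
\label{formula}
\end{equation}
is a rational function of $z$ without poles in $\overline{\bbC_+}$, and it solves
\eqref{sz}. The singular values of $H_v$ are the $\lambda_j$, all simple. The
projection of $v$ onto $\Ker(H_v^2-\lambda_j^2)$ has squared norm
$2\pi\kappa_j\lambda_j^2$.
\end{theorem}

In the notation of \cite{GP1}, this is the case $\nu_j^2=2\pi\kappa_j$,
$\Re\omega_j(0)=0$, with $Z=2\pi\mathcal A^*$. Our aim is to prove the following.

\begin{proposition}\label{block}
There is $\tau>0$ such that for every $N\geq1$ there is a rational solution $u^N$
of \eqref{sz} with
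$$
\norm{u^N(0)}_r\leq C_rN\quad\text{for all }r\geq0,\qquad
\norm{u^N(\tau)}_{L^\infty}\geq2N^{3/2}.
$$
The constants $C_r$ do not depend on $N$.
\end{proposition}

\subsection{The choice of the singular values}

We take the $\lambda_j^2$ to be integers, so that the off-diagonal part of $Z(t)$
is periodic. We also let their density vanish at the ends of their range, in
order to avoid a loss of $\log N$ in Lemma~\ref{sum}. Set
$$
\chi(y)=\max(0,1-\abs{y-2}),\qquad n_0(x)=\int_{-\infty}^x\chi(x'/N)\,dx'.
$$
The function $n_0$ is $1$-Lipschitz and increases from $0$ to $N$ on $[N,3N]$.
For $j=1,\dots,N$, let $\mu_j$ be the least integer with $n_0(\mu_j)\geq j$. Then
$N<\mu_1<\dots<\mu_N=3N$. The counting function
$n(x)=\#\{j:\mu_j\leq x\}=\lfloor n_0(\lfloor x\rfloor)\rfloor$ satisfies
$\abs{n-n_0}\leq2$. We write $y_j=\mu_j/N\in[1,3]$.

\begin{lemma}\label{sum}
Let $\abs{\Im\zeta}\leq1$, and let $\ell$ be an index minimising
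$\abs{\mu_\ell-\Re\zeta}$. Then, with an absolute constant $C$,
$$
\Bigl|\sum_{k\neq\ell}\frac{h(y_k)}{\mu_k-\zeta}\Bigr|\leq C\norm{h}_{C^1},
\qquad h\in C^1[1,3].
$$
\end{lemma}
\begin{proof}
Let $\xi=\Re\zeta$. For $k\neq\ell$ we have
$1\leq\abs{\mu_k-\mu_\ell}\leq2\abs{\mu_k-\xi}$. Hence
$\abs{h(y_k)-h(y_\ell)}\leq2N^{-1}\norm{h}_{C^1}\abs{\mu_k-\zeta}$, and it
suffices to treat $h=1$. The same inequality gives
$\sum_{k\neq\ell}\abs{\mu_k-\xi}^{-2}\leq C$. So, at the cost of a bounded error,
we may replace $\zeta$ by $\xi+i$ and then restore the term $k=\ell$. Integration
by parts gives
$$
\sum_{k=1}^N\frac1{\mu_k-\xi-i}
=\int\frac{\chi(y)\,dy}{y-(\xi+i)/N}+\int\frac{n(x)-n_0(x)}{(x-\xi-i)^2}\,dx.
$$
The first integral is bounded by $\norm{\widehat\chi}_{L^1}<\infty$ and the second
by $2\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{block}}

Let $v$ be the solution \eqref{formula} with $\lambda_j=\sqrt{\mu_j}$,
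$\kappa_j=1$ and $\varphi_j(0)=0$. Let $\tau$ be a large integer multiple of
$2\pi$, to be fixed independently of $N$. We take
$u^N(x,t)=\overline{v(-x,\tau-t)}$. Thus we need a lower bound for $v$ at time
$0$ and an upper bound at time $\tau$.

\emph{Step 1: the amplitude at time $0$.}
We have $Z(0)=-iD\Gamma$ and $X(0)=D\1$, where $D=\diag(\lambda_j)$ and
$\Gamma_{jk}=(\lambda_j+\lambda_k)^{-1}$. The matrix $\Gamma$ is invertible,
being the Gram matrix of the functions $e^{-\lambda_jx}$ in $L^2(0,\infty)$. Since
$D\Gamma+\Gamma D=\jap{\cdot,\1}\1$, we obtain
$$
v(0,0)=\jap{\Gamma^{-1}\1,\1}
=\operatorname{Tr}\bigl(\Gamma^{-1}(D\Gamma+\Gamma D)\bigr)
=2\sum_{j=1}^N\lambda_j\geq2N^{3/2}.
$$

\emph{Step 2: a pointwise bound at time $\tau$.}
In this step, constants are independent of both $N$ and $\tau$. We have
$X_j(\tau)=\sqrt{Ny_j}$ and
$$
Z_{jk}(\tau)=\tau\mu_j\delta_{jk}-iK(y_j,y_k),\qquad
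K(y,y')=\frac{\sqrt y}{\sqrt y+\sqrt{y'}}.
$$
The kernel $K$ is smooth on $[1,3]^2$, and $K(y,y)=1/2$. Let
$\abs{\Im z}\leq1/4$, $\eps=1/\tau$ and $\zeta=\eps z$, and let $\ell$ be as in
Lemma~\ref{sum}. Suppose that $f\in\bbC^N$ and $\beta\in\bbC$ satisfy
\begin{equation}
(\mu_j-\zeta)f_j-i\eps\sum_kK(y_j,y_k)f_k=\beta\sqrt{y_j},\qquad j=1,\dots,N.
\label{system}
\end{equation}
Define $h(y)=\beta\sqrt y+i\eps\sum_kK(y,y_k)f_k$ on $[1,3]$. Then
$(\mu_j-\zeta)f_j=h(y_j)$, and therefore
\begin{equation}
h(y)=\beta\sqrt y+i\eps K(y,y_\ell)f_\ell
+i\eps\sum_{k\neq\ell}\frac{K(y,y_k)h(y_k)}{\mu_k-\zeta}.
\label{heq}
\end{equation}
Apply Lemma~\ref{sum} to $K(y,\cdot)h$ and to $\partial_yK(y,\cdot)h$. It shows
that the last sum has $C^1$ norm at most $C\norm{h}_{C^1}$. For small $\eps$ it
follows that
$$
\norm{h}_{C^1}\leq C(\abs{\beta}+\eps\abs{f_\ell}).
$$
Now put $y=y_\ell$ in \eqref{heq}. Since $\abs{\Im\zeta}\leq\eps/4$,
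$$
\tfrac\eps4\abs{f_\ell}\leq\abs{(\mu_\ell-\zeta-\tfrac{i\eps}2)f_\ell}
\leq C\abs{\beta}+C\eps\norm{h}_{C^1}\leq C\abs{\beta}+C\eps^2\abs{f_\ell}.
$$
We fix $\tau$ so large that the last term can be absorbed as well. Then
$\abs{f_\ell}\leq C\abs{\beta}/\eps$ and $\norm{h}_{C^1}\leq C\abs{\beta}$.

For $\beta=0$ this gives $f=0$, so $Z(\tau)-z$ is invertible. The vector
$f=(Z(\tau)-z)^{-1}X(\tau)$ solves \eqref{system} with $\beta=\eps\sqrt N$. Using
Lemma~\ref{sum} once more, we find
\begin{equation}
\abs{v(z,\tau)}=\Bigl|\sum_kf_k\Bigr|\leq\abs{f_\ell}+C\norm{h}_{C^1}\leq C\sqrt N,
\qquad\abs{\Im z}\leq1/4.
\label{strip}
\end{equation}

\emph{Step 3: Sobolev norms at time $\tau$.}
We have $\norm{Z(\tau)}\leq4\tau N$ and $\norm{X(\tau)}\norm{\1}\leq2N^{3/2}$.
Hence $\abs{v(z,\tau)}\leq4N^{3/2}/\abs{z}$ for $\abs{z}\geq8\tau N$. Together
with \eqref{strip}, this gives
$$
\int_\bbR\abs{v(x-i/4,\tau)}^2dx\leq CN^2.
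$$
The rational function $v(\cdot,\tau)$ vanishes at infinity and has no poles in
$\Im z\geq-1/4$. So the integral above equals
$\frac1{2\pi}\int_0^\infty e^{\xi/2}\abs{\widehat v(\xi,\tau)}^2d\xi$, and
$\norm{v(\tau)}_r\leq C_rN$ for every $r$. \qed

\section{Asymptotic velocities: proof of Theorem~\ref{multiple}}\label{sec.vel}

For simple singular values, asymptotic velocities appear in \cite{Po2,GG3} as the
speeds of solitons and breathers. We need only a weak description of them, but
one that allows multiplicities.

Let $u_0\in W^s$. For each singular value $\lambda$, let $u_\lambda$ be the
projection of $u_0$ onto $\Ker(H_{u_0}^2-\lambda^2)$. We have
$$
u_0=\lim_{\eps\to0+}H_{u_0}(1-i\eps x)^{-1}\in\overline{\Ran H_{u_0}}
=(\Ker H_{u_0}^2)^\perp,
$$
so $u_0=\sum_\lambda u_\lambda$, where the sum is over distinct singular values.
Set
$$
L_\infty=\frac1{2\pi}\sum_\lambda\jap{\cdot,u_\lambda}u_\lambda,\qquad
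c_\lambda=\frac{\norm{u_\lambda}^2}{2\pi},\qquad
m=\sum_\lambda\norm{u_\lambda}^2\delta_{c_\lambda}.
$$
Note that $m(\{0\})=0$.

\begin{lemma}\label{velocity}
Let $g\in H^2$. As $t\to+\infty$, the image of the measure $\abs{V(t)g}^2dx$ under
$x\mapsto x/t$ converges weakly to the spectral measure of $L_\infty$ associated
with $g$. The image of $\abs{u(t)}^2dx$ converges weakly to $m$.
\end{lemma}
\begin{proof}
We have $w_\sigma=\sum_\lambda e^{-i\sigma\lambda^2}u_\lambda$, with convergence in
$H^2$ uniform in $\sigma$. Hence the set $\{w_\sigma\}$ is relatively compact, and
$L(t)/t\to L_\infty$ in norm.

Fix $\zeta\in\bbC_+$. The Toeplitz operator $tR(t\zeta)$ has symbol
$(x/t-\zeta)^{-1}$, so it tends strongly to $-\zeta^{-1}I$. Also
$\norm{tR_t(t\zeta)}\leq1/\Im\zeta$. By \eqref{res1},
$$
tR(t\zeta)=tR_t(t\zeta)\bigl(I+t^{-1}L(t)\cdot tR(t\zeta)\bigr).
$$
It follows that $tR_t(t\zeta)\to(L_\infty-\zeta)^{-1}$ strongly. Therefore
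$$
\int\frac{\abs{V(t)g}^2}{x/t-\zeta}\,dx=\jap{tR_t(t\zeta)g,g}
\to\jap{(L_\infty-\zeta)^{-1}g,g},
$$
uniformly for $g$ in compact sets. For positive measures of the same total mass,
convergence of Cauchy transforms implies weak convergence. This proves the first
claim. For the second, take $g=w_t$ and observe that its spectral measure is $m$
for every $t$.
\end{proof}

\begin{proposition}\label{liminf}
Let $g$ be a unit vector with $H_{u_0}^2g=\lambda^2g$, $\lambda>0$, and
$L_\infty g=cg$. Then, with $C$ depending only on $s$ and $\gamma$,
$$
\liminf_{t\to+\infty}\norm{u(t)}_s\geq
\frac\lambda C\Bigl(\frac{\lambda^2}{m(\{c\})}\Bigr)^\gamma.
$$
The right side is understood as $+\infty$ if $m(\{c\})=0$.
\end{proposition}
\begin{proof}
Suppose that $\norm{u(t_n)}_s\leq K$ for a sequence $t_n\to+\infty$. Let
$\delta>0$ and $I_n=\{x:\abs{x/t_n-c}\leq\delta\}$. We have
$$
\lambda=\norm{H_{u(t_n)}V(t_n)g}\leq
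\sup_{I_n}\abs{u(t_n)}+CK\norm{V(t_n)g}_{L^2(\bbR\setminus I_n)}.
$$
The last term tends to zero by Lemma~\ref{velocity}. So for large $n$ there is
$x_n\in I_n$ with $\abs{u(x_n,t_n)}\geq\lambda/2$. By \eqref{holder},
$\abs{u(x,t_n)}\geq\lambda/4$ whenever
$\abs{x-x_n}\leq l:=(\lambda/(4CK))^{1/\gamma}$. For large $n$ these points
satisfy $\abs{x/t_n-c}\leq2\delta$. Lemma~\ref{velocity} now gives
$m([c-2\delta,c+2\delta])\geq\lambda^2l/8$. Letting $\delta\to0$, we obtain
$m(\{c\})\geq\lambda^2l/8$, which is the required lower bound on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{multiple}]
If $\lambda$ is multiple, choose a unit vector $g\in\Ker(H_{u_0}^2-\lambda^2)$
orthogonal to $u_\lambda$. Then $L_\infty g=0$. Since $m(\{0\})=0$, the claim
follows from Proposition~\ref{liminf}.
\end{proof}

\section{Generic solutions: proof of Theorem~\ref{main}(ii)}\label{sec.gen}

Now $1/2<s\leq\infty$, and $\Phi(t)$ denotes the flow map of \eqref{sz}. Every
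neighbourhood of $u_0$ in $W^s$ contains a set
\begin{equation}
\{u_0+q:\ q\in W^s,\ \norm{q}_k<\delta_0\}
\label{ball}
\end{equation}
with $\delta_0>0$ and a finite $k\in(1/2,s]$. We construct two sequences of dense
open sets.

\subsection{Growth along a sequence of times}

The next lemma is a simple form of decoupling by translation; compare
\cite[Lemma 2.1]{Ch}.

\begin{lemma}\label{glue}
For $u_0,q\in W^s$ and $T>0$,
$$
\liminf_{y\to\infty}\norm{\Phi(T)(u_0+q(\cdot-y))}_{L^\infty}
\geq\norm{\Phi(T)q}_{L^\infty}.
$$
\end{lemma}
\begin{proof}
Let $v(t)=\Phi(t)q$, $a_y(t)=(\Phi(t)u_0)(\cdot+y)$ and
$b_y(t)=\Phi(t)(u_0(\cdot+y)+q)$. By \eqref{dexp}, these functions are bounded in
$L^\infty$, uniformly in $y$ and in $t\in[0,T]$. Hence $e_y=b_y-a_y-v$ satisfies
$$
\norm{\partial_te_y}\leq C\norm{e_y}+C\norm{a_yv},\qquad e_y(0)=0.
$$
For each $t$, the function $\Phi(t)u_0$ vanishes at infinity. So
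$\int_0^T\norm{a_yv}\,dt\to0$ by dominated convergence, and
$\norm{e_y(T)}\to0$ by Gronwall's lemma. Thus $b_y(T)\to v(T)$ weakly in $L^2$.
The claim follows, because the $L^\infty$ norm is translation invariant and lower
semicontinuous under weak $L^2$ convergence.
\end{proof}

\begin{lemma}\label{dense1}
For every $n\geq1$, the set
$$
\Omega_n=\{u_0\in W^s:\ \norm{\Phi(T)u_0}_{L^\infty}^2>n\,\omega(T)
\text{ for some }T>n\}
$$
is open and dense in $W^s$.
\end{lemma}
\begin{proof}
The set is open by continuity of the flow. Consider a set \eqref{ball}, and fix
$0<\delta<\delta_0/C_k$, with $C_k$ from Proposition~\ref{block}. Put
$$
q_N=\frac\delta N\,u^N(0),\qquad T_N=\frac{\tau N^2}{\delta^2}.
$$
Then $\norm{q_N}_k<\delta_0$. By scaling, $\Phi(T_N)q_N=\frac\delta Nu^N(\tau)$,
and so
$$
\norm{\Phi(T_N)q_N}_{L^\infty}^2\geq4\delta^2N=4\delta^3\tau^{-1/2}\,T_N^{1/2}.
$$
Since $\omega(t)=o(t^{1/2})$, we can fix $N$ such that $T_N>n$ and the right side
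exceeds $n\,\omega(T_N)$. By Lemma~\ref{glue}, $u_0+q_N(\cdot-y)\in\Omega_n$ for
large $y$.
\end{proof}

\subsection{Growth at all large times}

For $u\in W^s$ and $\eps>0$, let $P_u(\eps)$ be the spectral projection of $H_u^2$
for the interval $(\eps^2,\infty)$, and let $N_u(\eps)$ be its rank. Let $\calO_n$
be the set of $u\in W^s$ for which there are a simple singular value $\lambda<1/2$
and a number $\eps>0$, not a singular value, such that
\begin{equation}
N_u(\eps)\norm{u_\lambda}^2+\norm{u-P_u(\eps)u}^2<\lambda^n.
\label{On}
\end{equation}
Here $u_\lambda$ is the projection of $u$ onto $\Ker(H_u^2-\lambda^2)$.

\begin{lemma}\label{dense2}
For every $n\geq1$, the set $\calO_n$ is open and dense in $W^s$.
\end{lemma}
\begin{proof}
The map $u\mapsto H_u^2$ is continuous in the operator norm. So the set is open,
by the continuity of isolated eigenvalues and of the corresponding spectral
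projections. We prove density in three steps.

\emph{Step 1: a family with two poles.}
For $a>0$, let $v_a$ be the function \eqref{formula} at $t=0$, with $N=2$ and
$$
(\lambda_1,\lambda_2)=(1+a,1),\quad(\kappa_1,\kappa_2)=(1,a^2),\quad
(\varphi_1(0),\varphi_2(0))=(\pi,0).
$$
Multiplying $Z(0)$ on both sides by $\diag(1,a)$, we can write
$$
v_a(z)=-i\Bigl\langle(Y_a-z)^{-1}\binom{-1-a}{a},\binom1a\Bigr\rangle,\qquad
Y_a=\begin{pmatrix}-i/2&-i(1+a)\\ i&-ia^2/2\end{pmatrix}.
$$
The eigenvalues $(-i\pm\sqrt{15})/4$ of $Y_0$ are not real. Hence
$\norm{(Y_a-x)^{-1}}\leq C/(1+\abs{x})$ for real $x$ and small $a$. It follows that
$v_a$ stays bounded in every Sobolev norm as $a\to0$. The projection of $v_a$ onto
$\Ker(H_{v_a}^2-1)$ has squared norm $2\pi a^2$.

\emph{Step 2: choosing the parameters.}
Consider a set \eqref{ball}. Choose $\lambda\in(0,1/2)$, not a singular value of
$H_{u_0}$, such that $\lambda\norm{v_a}_k<\delta_0$ for all small $a$. Next choose
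$\eps\in(0,\lambda)$, not a singular value of $H_{u_0}$, and then a small $a$, such
that
\begin{equation}
(N_{u_0}(\eps)+2)\,2\pi\lambda^2a^2+\norm{u_0-P_{u_0}(\eps)u_0}^2<\lambda^n.
\label{choice}
\end{equation}
This is possible because $P_{u_0}(\eps)u_0\to u_0$ as $\eps\to0$. Let
$q_y=\lambda v_a(\cdot-y)$ and $u=u_0+q_y$. Then $u$ belongs to the set
\eqref{ball}.

\emph{Step 3: the limit $y\to\infty$.}
The operator $H_{q_y}$ is a fixed operator of rank two conjugated by a translation,
so it tends to zero strongly. Since $H_{u_0}$ is compact, $H_{q_y}H_{u_0}$ and its
adjoint $H_{u_0}H_{q_y}$ tend to zero in norm. Therefore
\begin{equation}
\norm{\psi(H_u^2)-\psi(H_{u_0}^2)-\psi(H_{q_y}^2)}\to0
\label{split}
\end{equation}
for polynomials $\psi$ with $\psi(0)=0$, and hence for all continuous $\psi$ with
$\psi(0)=0$.

Let $\Sigma$ be the union of the spectra of $H_{u_0}^2$ and $H_{q_y}^2$; it does not
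depend on $y$. By \eqref{split}, the spectrum of $H_u^2$ eventually lies in any
given neighbourhood of $\Sigma$. So \eqref{split} also holds for the indicator of an
interval whose endpoints are positive and outside $\Sigma$. The two projections
subtracted in \eqref{split} are then asymptotically orthogonal, so their ranks add
for large $y$. Moreover $\psi(H_{u_0}^2)q_y\to0$ and $\psi(H_{q_y}^2)u_0\to0$.

For the interval $(\eps^2,\infty)$, this gives $N_u(\eps)=N_{u_0}(\eps)+2$ for large
$y$, and $u-P_u(\eps)u\to u_0-P_{u_0}(\eps)u_0$. For a small interval around
$\lambda^2$, it gives a simple singular value $\lambda(y)\to\lambda$ of $H_u$ with
$\norm{u_{\lambda(y)}}^2\to2\pi\lambda^2a^2$. By \eqref{choice}, $u\in\calO_n$ for
large $y$.
\end{proof}

\subsection{Concluding the proof}

By Lemmas~\ref{dense1} and \ref{dense2} and Baire's theorem,
$$
G=\bigcap_{n\geq1}(\Omega_n\cap\calO_n)
$$
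is a dense $G_\delta$ subset of $W^s$. Let $u_0\in G$, and let $r\in(1/2,s]$ be
finite. We apply the previous sections with $r$ in place of $s$, and with a
corresponding $\gamma$.

The second relation in \eqref{m1} holds by the definition of $\Omega_n$. The first
one follows from it by \eqref{bg}.

Next, choose $t_n\geq2$ with $\log(2+\norm{u(t_n)}_r)\geq n\,\omega(t_n)$. By
\eqref{dexp} and the monotonicity of $\omega$, there is $c>0$, independent of $n$,
such that $\log(2+\norm{u(t)}_r)\geq cn\,\omega(t)$ on $[t_n-1,t_n]$. For $cn\geq1$,
this interval contributes at least $e^{cn-1}-2$ to the integral in \eqref{m2}. This
proves \eqref{m2}.

Finally, let $\lambda$ and $\eps$ be as in the definition of $\calO_n$, and let $g$
be a unit vector spanning $\Ker(H_{u_0}^2-\lambda^2)$. Then $L_\infty g=c_\lambda g$.
The number $m(\{c_\lambda\})$ is the sum of $\norm{u_{\lambda'}}^2$ over those
$\lambda'$ for which $\norm{u_{\lambda'}}=\norm{u_\lambda}$. Splitting this sum at
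$\lambda'=\eps$ and using \eqref{On}, we get $m(\{c_\lambda\})<\lambda^n$. If
$(n-2)\gamma\geq1$, Proposition~\ref{liminf} gives
$$
\liminf_{t\to+\infty}\norm{u(t)}_r\geq C^{-1}\lambda^{1-(n-2)\gamma}
\geq C^{-1}2^{(n-2)\gamma-1}.
$$
Letting $n\to\infty$, we obtain \eqref{m3}. \qed

\begin{thebibliography}{99}

\bibitem{AAK}
V.~M.~Adamyan, D.~Z.~Arov, M.~G.~Krein,
\emph{Analytic properties of Schmidt pairs for a Hankel operator and the generalized
Schur--Takagi problem}, Math. USSR-Sb. \textbf{15} (1971).

\bibitem{BG}
H.~Brezis, T.~Gallou\"et,
\emph{Nonlinear Schr\"odinger evolution equations},
Nonlinear Anal. \textbf{4} (1980).

\bibitem{Ch}
X.~Chen,
\emph{Infinite cascades for the cubic nonlinear half-wave equation on the line},
arXiv:2609.27813.

\bibitem{GG1}
P.~G\'erard, S.~Grellier,
\emph{The cubic Szeg\H{o} equation},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem{GG2}
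P.~G\'erard, S.~Grellier,
\emph{The cubic Szeg\H{o} equation and Hankel operators},
Ast\'erisque \textbf{389} (2017).

\bibitem{GG3}
P.~G\'erard, S.~Grellier,
\emph{Soliton and breather resolution for the cubic Szeg\H{o} flow on the line},
arXiv:2606.20775.

\bibitem{GP1}
P.~G\'erard, A.~Pushnitski,
\emph{An inverse problem for Hankel operators and turbulent solutions of the cubic
Szeg\H{o} equation on the line}, J. Eur. Math. Soc.; arXiv:2202.03783.
Statements are numbered as in the version of February 2022.

\bibitem{GP2}
P.~G\'erard, A.~Pushnitski,
\emph{The cubic Szeg\H{o} equation on the real line: explicit formula and
well-posedness on the Hardy class}, Comm. Math. Phys. \textbf{405} (2024);
arXiv:2307.06734.

\bibitem{Ha}
Z.~Hani,
\emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear
Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014).

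\bibitem{Po1}
O.~Pocovnicu,
\emph{Traveling waves for the cubic Szeg\H{o} equation on the real line},
Anal. PDE \textbf{4} (2011).

\bibitem{Po2}
O.~Pocovnicu,
\emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and
applications}, Discrete Contin. Dyn. Syst. \textbf{31} (2011).

\bibitem{Th}
J.~Thirouin,
\emph{On the growth of high Sobolev norms for certain one-dimensional Hamiltonian PDEs},
arXiv:1506.04181.

\end{thebibliography}

\end{document}
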